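\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ed}{\mathscr E}
\newcommand{\Tr}{\mathscr T}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\ii}{\mathrm i}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Pf}{\noindent{\bf Proof. }}
\newcommand{\bl}{$\blacksquare$}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Spectral type of maximal abelian covers]{Absolutely continuous spectrum for free metabelian groups and maximal abelian covers of infinite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the maximal abelian cover of a vertex-transitive graph of subexponential growth and degree at least three has purely absolutely continuous spectrum. The same holds for the standard Cayley graphs of all free metabelian groups. The exclusion of singular continuous spectrum requires no symmetry of the graph and allows arbitrary bounded weights and potentials.
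\end{abstract}

\maketitle

\tableofcontents

\section{\bf Introduction}
\label{intro}

The {\it spectral measure} of a Cayley graph goes back to H. Kesten \cite{Ke}. Its type is known for few groups. For virtually abelian and virtually free groups it has no singular continuous part (see the introduction of \cite{Bo} for references). On the lamplighter group $\Z_2\wr\Z$ it can be pure point \cite{GZ}, and for other weights and generators it can be singular continuous, see \cite{Gr} and \cite{GS}.

A. Thom conjectured that singular continuous spectrum never occurs for self-adjoint elements of the group ring of a torsion-free group (\cite{Th}; see also \cite{Gr}, Remarks 13). For natural generators of many groups, eigenvalues were excluded by R. Grigorchuk and Ch. Pittet \cite{GP}, and C. Bordenave \cite{Bo} proved that the spectral measure is log-H\"older continuous. Such estimates do not exclude a singular continuous part, and \cite{Bo} points out the lack of methods for proving absolute continuity.

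A basic supply of torsion-free groups is given by the quotients $F/[N,N]$, where $F$ is a free group and $N$ is a normal subgroup. For $N=[F,F]$ these are the {\it free metabelian groups}. The Cayley graph of $F/[N,N]$ is the {\it maximal abelian cover} $X^\ab$ of the Cayley graph $X$ of $F/N$, that is, the cover with deck group $H_1(X,\Z)$.

For a finite graph $X$ the spectral type of $X^\ab$ is understood. Floquet theory excludes singular continuous spectrum. Yu. Higuchi and Y. Nomura \cite{HN} conjectured that $X^\ab$ has no eigenvalues when $X$ is regular, and this was proved by W. Li, M. Magee, M. Sabri and J. Thomas \cite{LMST}. For an infinite graph the deck group usually has infinite rank, and there are no band functions to work with. Two questions arise:

\medskip

(a) {\it For which infinite graphs $X$ is $X^\ab$ free of singular continuous spectrum?}

(b) {\it Is the spectrum of $X^\ab$ purely absolutely continuous when $X$ is vertex-transitive?}

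\medskip

The Fourier transform on the deck group turns these into questions on the density of states of a particle on $X$ in a random magnetic field. The eigenvalues of such operators are not monotone in the random variables. On $\Z^2$, Wegner estimates near the spectral edges were obtained in \cite{KNNN} for a special class of fields, and by L. Erd\H os and D. Hasler \cite{EH} for independent fluxes separated from $0$ and $\pi$. The bound in \cite{EH} grows faster than the volume, and so it does not give absolute continuity.

We answer both questions for graphs of subexponential growth whose degrees are bounded and at least $3$. The main result, proved in \S\,\ref{main}, is that on $X^\ab$ the lift of {\it every} bounded Jacobi operator on such a graph has no singular continuous spectrum. It follows that the answer to (b) is positive for these graphs, and that the standard Cayley graph of a free metabelian group of any rank has purely absolutely continuous spectrum. We do not prove Thom's conjecture for arbitrary elements of the group rings of these groups.

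The proof has two parts. In \S\,\ref{aver} we show that generalized eigenfunctions with energies in a fixed null set carry no current. This rests on spectral averaging in the manner of Birman and Solomyak \cite{BS}. In \S\,\ref{alg} we show that, outside a countable set of energies, a generic magnetic field admits no such solutions.

The role of the current, and the fact that a nontrivial flux forces a current around a cycle on which a solution does not vanish, are taken from \cite{EH}. In that paper the energy is restricted so that such a cycle can be found. At other energies one has to deal with solutions supported on forests, which are familiar from the theory of eigenvalues of universal covers \cite{Ao}, \cite{BGM}. We exclude them by counting transcendence degrees.

The notation is introduced in \S\,\ref{prelim}. In \S\,\ref{expo} we give a partial result for amenable groups of exponential growth, which applies to all free solvable groups.

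\section{\bf Abelian covers and magnetic operators}
\label{prelim}

Throughout the paper $X=(V,\Ed)$ is a connected graph, possibly with loops and multiple edges. Each edge $e$ is oriented from a vertex $e_-$ to a vertex $e_+$. We assume that
\begin{equation}
\label{deg}
3\le\deg x\le d,\qquad x\in V,
\end{equation}
a loop being counted twice. Loops and pairs of parallel edges are regarded as cycles. By $B_R$ we denote the ball of radius $R$ about a fixed vertex.

Fix a bounded family of positive weights $a_e$, $e\in\Ed$, and a bounded real function $b$ on $V$. Let $\T=\R/2\pi\Z$ and $\Omega=\T^\Ed$. For $\omega\in\Omega$, put $\zeta_e=e^{\ii\omega_e}$ and define a bounded self-adjoint operator on $\ell^2(V)$ by
$$
H_\omega=b+\sum_{e\in\Ed}K_e(\omega_e),\qquad
K_e(s)=a_e\big(e^{\ii s}\,\mathbf e_{e_+e_-}+e^{-\ii s}\,\mathbf e_{e_-e_+}\big),
$$
where the $\mathbf e_{xy}$ are the matrix units. For $\omega=0$ this is a Jacobi operator $H_0$ on $X$. Its lift to $X^\ab$ is denoted by $H^\ab$.

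Consider the cover of $X$ with vertex set $V\times\bigoplus_\Ed\Z$ in which $e$ lifts to the edges from $(e_-,n)$ to $(e_+,n+1_e)$. A closed path lifts to a closed path exactly when it is homologous to zero. Hence each component of this cover is a copy of $X^\ab$. The Fourier transform in $n$ shows that
\begin{equation}
\label{floq}
\text{a direct sum of copies of }H^\ab\text{ is unitarily equivalent to }\int_\Omega^\oplus H_\omega\,d\omega,
\end{equation}
where $d\omega$ is normalized Haar measure.

We shall allow more general distributions of the phases. A probability measure $\Prob$ on $\Omega$ is called {\it admissible} if, for each $e$, the conditional distribution of $\omega_e$ given all the other coordinates is almost surely absolutely continuous. Thus a Borel subset of $\Omega$ is $\Prob$-null if, for some $e$, all its sections in the direction of $\omega_e$ have Lebesgue measure zero. Haar measure is admissible.

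Let $E_\omega$ be the spectral measure of $H_\omega$. Choose positive numbers $c_x$ with finite sum and put
$$
\rho_\omega^{xy}(\Delta)=(E_\omega(\Delta)\delta_y,\delta_x),\qquad
\rho_\omega=\sum_xc_x\rho_\omega^{xx},\qquad
w(x,y)=\frac{d\rho^{xy}_\omega}{d\rho_\omega}(\lambda).
$$
For $\rho_\omega$-almost all $\lambda$, the matrix $w$ is nonzero and positive semidefinite, and its columns solve the equation $H_\omega\psi=\lambda\psi$. Here and below this equation is understood pointwise, with no condition at infinity.

Write $w(x,y)=(\xi_x,\xi_y)$, where the vectors $\xi_x$ span a Hilbert space, and choose an orthonormal basis $\{u_k\}$ of that space. Then $\sum_yH_\omega(x,y)\xi_y=\lambda\xi_x$. Therefore the functions $\psi_k(x)=(\xi_x,u_k)$ satisfy
\begin{equation}
\label{expan}
H_\omega\psi_k=\lambda\psi_k,\qquad w(x,y)=\sum_k\psi_k(x)\overline{\psi_k(y)}.
\end{equation}

We say that a function $\psi$ on $V$ {\it carries no current} if
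$$
\zeta_e\,\psi(e_-)\overline{\psi(e_+)}\in\R\qquad\text{for all }e\in\Ed.
$$

Finally, let $\Tr$ be the set of all eigenvalues of the compressions of $H_0$ to $\ell^2(T)$, where $T$ runs over the finite sets of vertices that induce a tree. The set $\Tr$ is at most countable. Phases on a forest can be removed by conjugating with a diagonal unitary matrix. Hence, if a finite set $U$ induces a forest, then the compression of $H_\omega$ to $\ell^2(U)$ has all its eigenvalues in $\Tr$, whatever $\omega$ is.

\section{\bf Spectral averaging and the vanishing of currents}
\label{aver}

In this section no assumption on the growth of $X$ is needed.

\begin{thm}
\label{nocur}
Let $\Prob$ be admissible and let $S\subset\R$ be a Borel set of Lebesgue measure zero. Then for $\Prob$-almost all $\omega$ and $\rho_\omega$-almost all $\lambda\in S$, the solutions $\psi_k$ in \eqref{expan} carry no current.
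\end{thm}

We need two lemmas. In both of them we fix an edge $e$ and all the phases except $s=\omega_e$. We write $H_s=A+K(s)$ with $K=K_e$, and index $E$, $\rho$ and $w$ by $s$ in place of $\omega$.

The first lemma is a consequence of the Birman--Solomyak formula \cite{BS}, see also \cite{Si}. We include the argument because the derivative $K'(s)$ has no definite sign.

\begin{lem}
\label{first}
For almost all $s$, the measure $\im\big(e^{\ii s}\rho_s^{e_-e_+}\big)$ vanishes on all Borel subsets of $S$.
\end{lem}

\Pf Let $\alpha<\beta$. By Krein's trace formula \cite{Kr}, there is a compactly supported function $\xi\in L^1(\R)$ such that
$$
\trace\big(p(H_\beta)-p(H_\alpha)\big)=\int p'(\lambda)\xi(\lambda)\,d\lambda
$$
for all polynomials $p$. The left-hand side is also equal to
$$
\int_\alpha^\beta\trace\big(K'(s)p'(H_s)\big)\,ds=\int p'\,d\nu,\quad\text{where}\quad
\nu(\Delta)=\int_\alpha^\beta\trace\big(K'(s)E_s(\Delta)\big)\,ds.
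$$
The compactly supported measures $\nu$ and $\xi\,d\lambda$ have the same moments, so they coincide. In particular, $\nu(S\cap J)=0$ for every interval $J$.

Since $\alpha$ and $\beta$ are arbitrary, for almost all $s$ we have $\trace\big(K'(s)E_s(S\cap J)\big)=0$ for all $J$ with rational endpoints. It remains to note that
$$
\trace\big(K'(s)E_s(\Delta)\big)=-2a_e\im\big(e^{\ii s}\rho_s^{e_-e_+}(\Delta)\big).\quad\blacksquare
$$

\medskip

Lemma \ref{first} controls only the sum over $k$ of the currents of the $\psi_k$. The next lemma rules out cancellation in this sum.

\begin{lem}
\label{second}
Suppose that $e$ is not a loop, and let $W_s(\lambda)$ be the $2\times2$ block of $w_s$ corresponding to $e_-$ and $e_+$. Then for almost all $s$ we have $\det W_s=0$ $\rho_s$-almost everywhere on $S$.
\end{lem}

\Pf Let $\im z>0$. Denote by $M(z)$ and $M_s(z)$ the same blocks of $(A-z)^{-1}$ and $(H_s-z)^{-1}$. We first prove that
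\begin{equation}
\label{detbound}
\int_0^{2\pi}\big(\det\im M_s(z)\big)^{1/2}\,ds\le\frac{128}{a_e}.
\end{equation}

Since $\im M(z)>0$, we can write $M(z)^{-1}=C-\ii Y$ with $C=C^*$ and $Y>0$. The resolvent identity gives $M_s(z)^{-1}=M(z)^{-1}+K(s)$. Put
$$
L(s)=Y^{-1/2}\big(C+K(s)\big)Y^{-1/2},\qquad Q(s)=\big(L(s)-\ii\big)^{-1}.
$$
Then $M_s(z)=Y^{-1/2}QY^{-1/2}$, $\im Q=Q^*Q$ and $Q'=-QL'Q$. Since $|\det K'(s)|=a_e^2$,
$$
a_e^2\det\im M_s(z)=\frac{a_e^2\,|\det Q|^2}{\det Y}=|\det Q'|\le\|Q'\|^2.
$$

We have $\|Q\|\le1$. The real and imaginary parts of the entries of $Q$ are eight functions of $s$ with values in $[-1,1]$. Each is a quotient of real trigonometric polynomials of degree at most $4$, with a positive denominator. Such a function is either constant or takes each value at most $8$ times on $[0,2\pi)$, so its variation is at most $16$. Thus $\int_0^{2\pi}\|Q'\|\,ds\le128$, and \eqref{detbound} follows.

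Now let $d\kappa_s=(\det W_s)^{1/2}\,d\rho_s$. The function $(\det W)^{1/2}$ is concave and homogeneous of degree one on positive semidefinite $2\times2$ matrices. Hence
$$
\int\frac{\eta\,d\kappa_s(t)}{(t-\lambda)^2+\eta^2}\le\big(\det\im M_s(\lambda+\ii\eta)\big)^{1/2},\qquad\eta>0.
$$
Choose open sets $O_m\supset S$ with $|O_m|\to0$. Integrating over $\lambda\in O_m$ and applying Fatou's lemma, we obtain
\begin{equation}
\label{gdef}
\pi\kappa_s(S)\le g(s):=\inf_m\,\liminf_{j\to\infty}\int_{O_m}\big(\det\im M_s(\lambda+\ii/j)\big)^{1/2}\,d\lambda.
\end{equation}
By \eqref{detbound} and Fatou's lemma, $\int_0^{2\pi}g\,ds\le128|O_m|/a_e$ for every $m$. So $g=0$ almost everywhere. \bl

\medskip

\noindent{\bf Proof of Theorem \ref{nocur}.}
Fix $e$. The numbers $\rho_\omega^{e_-e_+}(S\cap J)$ and the quantity $g$ in \eqref{gdef} are Borel functions of $\omega$. Since $\Prob$ is admissible, the conclusions of both lemmas hold for $\Prob$-almost all $\omega$. As $\Ed$ is countable, they hold for all edges simultaneously.

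For such $\omega$, for $\rho_\omega$-almost all $\lambda\in S$ and for every $e$, the number $\zeta_ew(e_-,e_+)$ is real and the vectors $\xi_{e_-}$, $\xi_{e_+}$ are linearly dependent. (For a loop the latter is trivial.) Write $\xi_{e_-}=\alpha u$ and $\xi_{e_+}=\beta u$ with $\|u\|=1$. Then
$$
\zeta_e\psi_k(e_-)\overline{\psi_k(e_+)}=\zeta_e\alpha\bar\beta\,|(u,u_k)|^2
=\zeta_ew(e_-,e_+)\,|(u,u_k)|^2\in\R.\quad\blacksquare
$$

\section{\bf Solutions that carry no current}
\label{alg}

Let $\mathbb K$ be the countable field generated over $\Q$ by the numbers $a_e$ and $b(x)$. We call $\omega$ {\it generic} if the numbers $\zeta_e$, $e\in\Ed$, are algebraically independent over $\mathbb K$.

If $\Prob$ is admissible, then almost every $\omega$ is generic. Indeed, a nonzero polynomial in the $\zeta_e$ is almost surely nonzero, by induction on the number of its variables, and there are countably many polynomials over $\mathbb K$.

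\begin{thm}
\label{growth}
Let $\omega$ be generic and let $\lambda\in\R\setminus\Tr$. If the equation $H_\omega\psi=\lambda\psi$ has a nonzero solution that carries no current, then
$$
\liminf_{R\to\infty}|B_R|^{1/R}\ge\Big(\frac{d+3}{d+2}\Big)^{1/3}.
$$
\end{thm}

We begin with the following observation.

\begin{lem}
\label{forest}
If $\omega$ is generic and $\psi$ carries no current, then the support of $\psi$ induces a forest.
\end{lem}

\Pf On the support, write $\psi(x)=r_x\eta_x$ with $r_x>0$ and $|\eta_x|=1$. If both ends of $e$ lie in the support, then
\begin{equation}
\label{signs}
\varepsilon_e:=\zeta_e\,\eta_{e_-}/\eta_{e_+}\in\{1,-1\}.
\end{equation}
Multiplying these relations around a cycle, we would get $\prod\zeta_e^{\pm1}=\pm1$, the product being taken over the edges of the cycle. This is impossible for generic $\omega$. \bl

\medskip

\noindent{\bf Proof of Theorem \ref{growth}.}
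Let $D$ be the support of $\psi$, viewed as an induced subgraph. Put $D_R=D\cap B_R$ and $n_R=|D_R|$. We keep the notation of Lemma \ref{forest}. By \eqref{signs}, the equation at a vertex $x\in D$ reads
\begin{equation}
\label{real}
\big(\lambda-b(x)\big)r_x=\sum\varepsilon_ea_er_y,
\end{equation}
where the sum is over the edges $e$ that join $x$ to a vertex $y\in D$.

Let $U\subset D$ be finite. The equations \eqref{real} with $x\in U$ form a linear system for the numbers $r_x$, $x\in U$, whose right-hand side involves only the $r_y$ with $y\in D\setminus U$ adjacent to $U$. Since $U$ induces a forest and $\lambda\notin\Tr$, the matrix of this system is invertible. Thus
\begin{equation}
\label{lincomb}
\text{each }r_x,\ x\in U,\text{ is a linear combination of these }r_y\text{ over }\mathbb K(\lambda).
\end{equation}
In particular, $D$ has no finite components.

Fix $R\ge0$ and take $U=D_{R+2}$. Every component of $U$ contains a vertex outside $B_{R+1}$, for otherwise it would be a finite component of $D$. So the number $c$ of components of $U$ satisfies
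$$
c\le n_{R+2}-n_{R+1}.
$$
Let $Z$ be the set of vertices outside $D$ that are adjacent to $D_R$. We estimate $|Z|$ from both sides.

Since $Z\subset B_{R+1}$, all the neighbors of $Z$ that belong to $D$ lie in $U$. For each $v\in Z$, choose one edge $e(v)$ joining $v$ to $U$. These edges are distinct. Let $\Ed'$ consist of all edges with both ends in $U$ and all edges from $Z$ to $U$ other than the $e(v)$. Consider the field $\mathbb L$ generated over $\mathbb K$ by the following numbers:

\smallskip

(i) $\lambda$;

(ii) $r_y$ for $y\in D_{R+3}\setminus D_{R+2}$;

(iii) $\eta_x$ for one vertex $x$ in each component of $U$;

(iv) $\zeta_e$ for $e\in\Ed'$.

\smallskip

By \eqref{lincomb}, $\mathbb L$ contains $r_x$ for every $x\in U$. By \eqref{signs}, it contains $\eta_x$ for every $x\in U$. Hence it contains all the values of $\psi$ on $U$. At a vertex $v\in Z$ we have $\psi(v)=0$, and the equation becomes
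$$
\sum a_e\zeta_e^{\pm1}\psi(y)=0,
$$
where the sum is over the edges $e$ that join $v$ to a vertex $y\in U$. Every term except the one with $e=e(v)$ lies in $\mathbb L$, and in that term $a_e\psi(y)$ is a nonzero element of $\mathbb L$. Therefore $\zeta_{e(v)}\in\mathbb L$.

Thus $\mathbb L$ contains $|\Ed'|+|Z|$ numbers that are algebraically independent over $\mathbb K$. Their number cannot exceed the number of generators (i)--(iv). Consequently,
\begin{equation}
\label{upper}
|Z|\le1+(n_{R+3}-n_{R+2})+c\le1+n_{R+3}-n_{R+1}.
\end{equation}

On the other hand, by \eqref{deg} there are at least $3n_R$ ends of edges at the vertices of $D_R$. The forest $D_{R+1}$ has at most $n_{R+1}$ edges, which account for at most $2n_{R+1}$ of these ends. The remaining ends belong to edges leading to $Z$. Hence
\begin{equation}
\label{lower}
d\,|Z|\ge3n_R-2n_{R+1}.
\end{equation}

Combining \eqref{upper} and \eqref{lower} with $n_R\le n_{R+1}\le n_{R+3}$, we get $(d+3)n_R\le(d+2)n_{R+3}+d$, that is,
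$$
n_{R+3}-d\ge\frac{d+3}{d+2}\,(n_R-d).
$$
Since $D$ is infinite, $n_R>d$ for large $R$. Iterating the last inequality completes the proof. \bl

\section{\bf The spectral type of maximal abelian covers}
\label{main}

The main result of the paper is the following theorem.

\begin{thm}
\label{mainthm}
Suppose that $X$ satisfies \eqref{deg} and
\begin{equation}
\label{slow}
\liminf_{R\to\infty}|B_R|^{1/R}<\Big(\frac{d+3}{d+2}\Big)^{1/3},
\end{equation}
which is the case if $X$ has subexponential growth. Then, for arbitrary bounded positive weights and an arbitrary bounded real potential:

{\rm(i)} for every admissible $\Prob$ and every $x\in V$, the mean spectral measure $\int\rho_\omega^{xx}\,d\Prob(\omega)$ is the sum of an absolutely continuous measure and a discrete measure carried by $\Tr$;

{\rm(ii)} the operator $H^\ab$ has no singular continuous spectrum, and its eigenvalues belong to $\Tr$.
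\end{thm}

\Pf Let $S$ be a Borel null set disjoint from $\Tr$. Almost every $\omega$ is generic and satisfies the conclusion of Theorem \ref{nocur}. If $\rho_\omega(S)>0$ for such an $\omega$, then for some $\lambda\in S$ one of the functions $\psi_k$ in \eqref{expan} is a nonzero solution that carries no current. By Theorem \ref{growth}, this contradicts \eqref{slow}.

Hence $E_\omega(S)=0$ almost surely. Since $\Tr$ is countable, this proves (i). Taking Haar measure for $\Prob$ and using \eqref{floq}, we obtain (ii). \bl

\medskip

We can now answer question (b) of the introduction. The eigenvalues are removed by the dimension count of Delyon and Souillard \cite{DS}, together with the theorem of \cite{LMST}: {\it the adjacency operator of the maximal abelian cover of a finite connected regular multigraph has no eigenvalues}.

\begin{thm}
\label{trans}
Let $X$ be an infinite connected vertex-transitive simple graph of subexponential growth and of finite degree $d\ge3$. Then the adjacency operator of $X^\ab$ has purely absolutely continuous spectrum.
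\end{thm}

\Pf Here $a_e=1$ and $b=0$. By Theorem \ref{mainthm}, it suffices to exclude eigenvalues. Let $\lambda$ be one, and put $P_\omega=E_\omega(\{\lambda\})$. By transitivity, the number $m=\int(P_\omega\delta_x,\delta_x)\,d\omega$ does not depend on $x$, and by \eqref{floq} it is positive. As the growth is subexponential, there is $R\ge2$ with $|B_R\setminus B_{R-2}|<m|B_R|$.

The dimension of the space of restrictions to $B_R$ of functions in the range of $P_\omega$ is at least $\sum_{x\in B_R}(P_\omega\delta_x,\delta_x)$. So for a set of $\omega$ of positive measure it exceeds $|B_R\setminus B_{R-2}|$. For such $\omega$ there is a nonzero restriction $\varphi$ that vanishes outside $B_{R-2}$. Extended by zero, $\varphi$ is an eigenfunction of $H_\omega$.

Take two copies of the subgraph induced by $B_R$. Join each vertex to its twin by as many edges as are needed to raise its degree to $d$. We obtain a finite connected $d$-regular multigraph $X'$, whose new edges meet only vertices outside $B_{R-1}$. The function $\varphi$ on the first copy is an eigenvector of the magnetic adjacency matrix of $X'$, whatever the phases on the second copy and on the new edges are. Hence $\lambda$ is an eigenvalue of this matrix for a set of phases of positive measure. By \eqref{floq} applied to $X'$, it is an eigenvalue of $(X')^\ab$, contrary to \cite{LMST}. \bl

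\medskip

For groups we can allow weights, by using the following part of \cite{Bo}, Theorem 1. {\it Let $p$ be a self-adjoint element of the group algebra of a finitely generated group. If some homomorphism to $\Z$ attains a positive maximum on the support of $p$ at exactly one point, then the spectral measure of $p$ has no atoms.}

\begin{thm}
\label{groups}
Let $F$ be the free group on $s_1,\dots,s_r$, $r\ge2$, and let $N$ be a normal subgroup such that $F/N$ has subexponential growth. Then, for all positive $p_1,\dots,p_r$, the operator
$$
\sum_{j=1}^rp_j\big(s_j+s_j^{-1}\big)\quad\text{on}\quad\ell^2\big(F/[N,N]\big)
$$
has purely absolutely continuous spectrum. In particular, this holds for the free metabelian group of rank $r$.
\end{thm}

\Pf Let $X$ have vertex set $F/N$, with an edge of weight $p_j$ from $x$ to $xs_j$ for all $x$ and $j$. This graph is $2r$-regular, and its fundamental group is $N$. So $X^\ab$ is the Cayley graph of $F/[N,N]$, and Theorem \ref{mainthm} excludes singular continuous spectrum.

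The exponent sum of $s_1$ is a homomorphism from $F/[N,N]$ to $\Z$. Among the elements $s_j^{\pm1}$ it is maximal only at $s_1$, so there are no eigenvalues. For the free metabelian group, $F/N=\Z^r$. \bl

\medskip

The quotient $F/N$ may also be any nilpotent group or any group of intermediate growth. The proof only uses \eqref{slow} with $d=2r$, so sufficiently slow exponential growth is allowed as well.

Part (i) of Theorem \ref{mainthm} applies to the model of \cite{EH} with no restriction on the energy or on the density of the fluxes.

\begin{cor}
The magnetic adjacency operator on $\Z^2$ with independent identically distributed fluxes, whose law has a density $v$, has an absolutely continuous density of states.
\end{cor}

\Pf Choose phases with the given fluxes and apply a gauge transformation with independent uniform angles at the vertices. This does not change the measures $\rho^{xx}_\omega$. In every square box, the resulting phases have joint density $\prod_fv(\Phi_f)$, where $\Phi_f$ is the flux through the plaquette $f$ and $v$ is normalized with respect to Haar measure.

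So the law of $\omega$ is translation invariant. It is also admissible, since the conditional density of $\omega_e$ is proportional to the product of the two factors that involve $e$. Theorem \ref{mainthm} excludes a singular continuous part, and atoms are excluded by the argument of \cite{DS} (or by \cite{Bo}, Theorem 2). \bl

\section{\bf The case of exponential growth}
\label{expo}

The hypotheses of Theorem \ref{mainthm} cannot simply be dropped, because $X^\ab=X$ when $X$ is a tree. Schr\"odinger operators on $\Z$ with bounded potentials can have singular continuous spectrum, and so can operators with radial potentials on a regular tree. The first example violates only \eqref{deg}, and the second only \eqref{slow}.

For Cayley graphs of amenable groups, the results of \S\,\ref{aver} and Lemma \ref{forest} still give absolute continuity outside the spectrum of the regular tree.

\begin{thm}
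\label{amen}
Let $F$ be as in Theorem \ref{groups}, and suppose that $F/N$ is amenable. Then the adjacency operator of the Cayley graph of $F/[N,N]$ has purely absolutely continuous spectrum on the set
$$
\big\{\lambda:\ |\lambda|>2\sqrt{2r-1}\,\big\}.
$$
\end{thm}

\Pf Let $X$ be the Cayley graph of $F/N$ with $a_e=1$ and $b=0$, and put $\tau=2\sqrt{2r-1}$. The measure $\mu=\int\rho_\omega^{xx}\,d\omega$ does not depend on $x$ and is the spectral measure of $X^\ab$. Let $\delta>0$ and let $S$ be a Borel null set on which $|\lambda|\ge\tau+\delta$. It suffices to show that $\mu(S)=0$.

Let $U\subset V$ be finite, and let $\partial U$ be the set of edges with exactly one end in $U$. By Theorem \ref{nocur} and Lemma \ref{forest}, for almost all $\omega$ and $\rho_\omega$-almost all $\lambda\in S$, the support of each $\psi_k$ induces a forest. The magnetic adjacency matrix of a forest with degrees at most $2r$ has norm at most $\tau$. Multiplying $H_\omega\psi_k=\lambda\psi_k$ by $\overline{\psi_k}$ and summing over $U$, we therefore get
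$$
\delta\sum_{x\in U}|\psi_k(x)|^2\le\frac12\sum_{e\in\partial U}\big(|\psi_k(e_-)|^2+|\psi_k(e_+)|^2\big).
$$
Now sum over $k$, integrate over $S$ with respect to $\rho_\omega$, and then integrate over $\omega$. By \eqref{expan}, this gives $\delta\,\mu(S)\,|U|\le|\partial U|$. Letting $U$ run through a F\o lner sequence, we find that $\mu(S)=0$. \bl

\medskip

Theorem \ref{amen} applies to all free solvable groups. It is not vacuous: the group $F/[N,N]$ is amenable, so the top of its spectrum is $2r>2\sqrt{2r-1}$.

For free solvable groups of derived length at least $3$, our method does not determine the spectral type on $[-2\sqrt{2r-1},2\sqrt{2r-1}\,]$. The count in \S\,\ref{alg} gives no contradiction for solutions supported on forests of fast exponential growth, and we do not know how to exclude them.

\begin{thebibliography}{KNNN}

\bibitem[Ao]{Ao} K. Aomoto, {\it Point spectrum on a quasi homogeneous tree}, Pacific J. Math. {\bf147} (1991), 231--242.

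\bibitem[BGM]{BGM} J. Banks, J. Garza-Vargas and S. Mukherjee, {\it Point spectrum of periodic operators on universal covering trees}, Int. Math. Res. Not. (2022).

\bibitem[BS]{BS} M.Sh. Birman and M.Z. Solomyak, {\it Remarks on the spectral shift function}, Zap. Nauchn. Sem. LOMI {\bf27} (1972), 33--46.

\bibitem[Bo]{Bo} C. Bordenave, {\it Logarithmic regularity of spectral measures on infinite graphs}, arXiv:2606.03006.

\bibitem[DS]{DS} F. Delyon and B. Souillard, {\it Remark on the continuity of the density of states of ergodic finite difference operators}, Comm. Math. Phys. {\bf94} (1984), 289--291.

\bibitem[EH]{EH} L. Erd\H os and D. Hasler, {\it Anderson localization for random magnetic Laplacian on $\Z^2$}, arXiv:1101.2139.

\bibitem[Gr]{Gr} \L. Grabowski, {\it Group ring elements with large spectral density}, Math. Ann. {\bf363} (2015), 637--656; arXiv:1409.3212.

\bibitem[GP]{GP} R. Grigorchuk and Ch. Pittet, {\it Laplace and Schr\"odinger operators without eigenvalues on homogeneous amenable graphs}, arXiv:2102.13542.

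\bibitem[GS]{GS} R. Grigorchuk and B. Simanek, {\it Spectra of Cayley graphs of the lamplighter group and random Schr\"odinger operators}, arXiv:1902.10129.

\bibitem[GZ]{GZ} R. Grigorchuk and A. \.Zuk, {\it The lamplighter group as a group generated by a 2-state automaton, and its spectrum}, Geom. Dedicata {\bf87} (2001), 209--244.

\bibitem[HN]{HN} Yu. Higuchi and Y. Nomura, {\it Spectral structure of the Laplacian on a covering graph}, European J. Combin. {\bf30} (2009), 570--585.

\bibitem[Ke]{Ke} H. Kesten, {\it Symmetric random walks on groups}, Trans. Amer. Math. Soc. {\bf92} (1959), 336--354.

\bibitem[KNNN]{KNNN} F. Klopp, S. Nakamura, F. Nakano and Y. Nomura, {\it Anderson localization for 2D discrete Schr\"odinger operators with random magnetic fields}, Ann. Henri Poincar\'e {\bf4} (2003), 795--811.

\bibitem[Kr]{Kr} M.G. Krein, {\it On the trace formula in perturbation theory}, Mat. Sbornik {\bf33} (1953), 597--626.

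\bibitem[LMST]{LMST} W. Li, M. Magee, M. Sabri and J. Thomas, {\it Eigenvalues of maximal abelian covers}, arXiv:2508.17332.

\bibitem[Si]{Si} B. Simon, {\it Spectral averaging and the Krein spectral shift}, Proc. Amer. Math. Soc. {\bf126} (1998), 1409--1413.

\bibitem[Th]{Th} A. Thom, {\it Sofic groups and Diophantine approximation}, Comm. Pure Appl. Math. {\bf61} (2008), 1155--1171.

\end{thebibliography}

\end{document}
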